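\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lema}[defi]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\RN}{\mathbf{R}^N}
\newcommand{\cM}{\mathcal{M}_{\lambda,\Lambda}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\sl #2}\medskip}

\begin{document}

\title[Serrin's problem for fully nonlinear equations]{Serrin's overdetermined problem for the Pucci operators and other fully nonlinear equations in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider positive viscosity solutions of
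\[
F(D^2u,Du,u)=0\quad{\rm in}\ \Omega,\qquad u\to0,\quad |Du|\to c\quad{\rm at}\ \partial\Omega,
\]
where $F$ is uniformly elliptic and rotation invariant. The model case is $\cM^\pm(D^2u)+f(u)=0$ with the Pucci operators $\cM^\pm$. We prove that a bounded domain $\Omega\subset\RN$ which carries such a solution is a ball. We assume no differentiability or convexity of $F$, and no regularity or convexity of $\Omega$. The corresponding theorem for exterior domains is also proved.
\end{abstract}
\maketitle

\section{Introduction}\label{section:1}

This paper is concerned with the symmetry of solutions to the overdetermined problem
\begin{equation}\label{eq:main}
\left\{\begin{aligned}
&F(D^2u,Du,u)=0,\quad u>0 &&{\rm in}\ \Omega,\\
&u(x)\to0,\quad |Du(x)|\to c &&{\rm as}\ x\to\partial\Omega .
\end{aligned}\right.
\end{equation}
Here $N\ge2$, $\Omega\subset\RN$ is a domain, that is, a nonempty connected open set, and $c\ge0$ is a constant. Our main example is $F=\cM^\pm(D^2u)+f(u)$. For $0<\lambda\le\Lambda<\infty$, the Pucci operators act on a symmetric matrix $X$ with eigenvalues $\alpha_i$ by
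\[
\cM^+(X):=\Lambda\sum_{\alpha_i>0}\alpha_i+\lambda\sum_{\alpha_i<0}\alpha_i,
\qquad \cM^-(X):=-\cM^+(-X).
\]

For $\lambda=\Lambda$ the problem is classical. Serrin \cite{Se} proved that a smooth bounded $\Omega$ must be a ball (see also \cite{We}), and exterior domains were treated in \cite{Re,AB,Si}. For equations with a variational structure, integral identities and rearrangements give other proofs \cite{BNST}, some of which apply to nonsmooth domains \cite{GL,Br,FZ}.

Much less is known for $\lambda<\Lambda$. Integral identities are then unavailable. Moreover, the corner lemma on which Serrin's moving plane argument rests is false for the Pucci operators, because a positive solution of $\cM^-(D^2w)=0$ in a right-angled wedge can vanish to an order higher than two at the edge. Birindelli and Demengel \cite{BD} obtained symmetry for some nonlinearities when $\Lambda/\lambda$ is close to one. Silvestre and Sirakov \cite{SS} obtained it in smooth bounded domains for operators which are continuously differentiable in $D^2u$. For the Pucci operators, they proved it if $N=2$ or if $\Omega$ is strictly convex. To our knowledge the remaining case has been open, even for $\cM^\pm(D^2u)=-1$ in a smooth domain of $\R^3$.

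Our aim is to settle this question for all uniformly elliptic, rotation invariant operators and, at the same time, for all bounded domains. On $F=F(X,p,s)$, defined for symmetric matrices $X$, $p\in\RN$ and $s\ge0$, we impose
\begin{enumerate}
\item[(F1)] $\lambda\tr(Y-X)\le F(Y,p,s)-F(X,p,s)\le\Lambda\tr(Y-X)$ whenever $X\le Y$.
\item[(F2)] For each $R>0$ there is an $L>0$ such that
\[
|F(X,p,s)-F(X,q,t)|\le L(|p-q|+|s-t|)\quad{\rm if}\ s,t\in[0,R].
\]
\item[(F3)] $F(OXO^T,Op,s)=F(X,p,s)$ for every orthogonal matrix $O$.
\end{enumerate}

\begin{rem}
(i) These conditions hold for $\cM^\pm(X)+b|p|+f(s)$ with $b\in\R$ and $f$ locally Lipschitz on $[0,\infty)$. They do not require $F$ to be differentiable, convex or homogeneous in $X$.

(ii) Solutions are continuous viscosity solutions. Under (F1) and (F2) they belong to $C^1(\Omega)$ (see \cite{CC,Sw}), so \eqref{eq:main} makes sense in any domain. Only the length of $Du$ is assumed to have a limit at $\partial\Omega$. This way of reading the boundary conditions goes back to \cite{GL}.
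\end{rem}

Our main result is

\begin{teo}\label{thm:bounded}
Assume \emph{(F1)--(F3)} and let $\Omega$ be a bounded domain. If \eqref{eq:main} has a solution $u$, then $\Omega$ is a ball, and $u$ is radially symmetric and strictly decreasing about its center.
\end{teo}

Next we consider exterior domains. Here we prescribe a constant $u_\infty>0$ with
\begin{equation}\label{eq:infty}
u<u_\infty\quad{\rm in}\ \Omega,\qquad u(x)\to u_\infty\quad{\rm as}\ |x|\to\infty,
\end{equation}
and we add the usual condition at infinity:
\begin{enumerate}
\item[(F4)] There is an $a\in(0,u_\infty)$ such that $F(X,p,\cdot)$ is nonincreasing on $[a,u_\infty]$ for all $X$ and $p$.
\end{enumerate}

\begin{teo}\label{thm:exterior}
Assume \emph{(F1)--(F4)} and let $\Omega$ be a domain whose complement is nonempty and compact. If \eqref{eq:main} has a solution $u$ satisfying \eqref{eq:infty}, then $\RN\setminus\Omega$ is a closed ball or a point, and $u$ is radially symmetric and strictly increasing in $\Omega$ about its center.
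\end{teo}

\begin{rem}
We do not treat the degenerate operators $|Du|^\alpha\cM^\pm(D^2u)$, which are allowed in \cite{BD}. Nor do we treat the distributional form of the Neumann condition used for the Laplacian in \cite{FZ}.
\end{rem}

Let us describe the proofs. One step resembles a device of Felmer and Ikoma \cite{FI} for the equation $-\cM^\pm(u'')+V(x)u=f(u)$ on the line. They invert the two monotone branches of a solution and compare them at equal heights $s=u(x)$; see Step 3 in the proof of \cite[Proposition 2.9]{FI} and Step 2 in \cite[Section 3]{FI}. Such a comparison does not require differentiating the operator. We make a similar comparison near $\partial\Omega$, the two branches now being $u$ and its mirror image.

At equal heights the unknown boundary disappears, and the condition on $|Du|$ turns into an oblique condition for the difference of the two inverse functions. We deduce a comparison principle in the thin layer $\{0<u<s_1\}$, which is Proposition \ref{prop:layer} below. It takes the place of the maximum principle for small domains in the method of Berestycki and Nirenberg \cite{BN} (cf.\ \cite{DS}). As a result, no corner lemma is needed.

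Several ingredients are borrowed. Inverting $u$ in one variable is the partial hodograph transform \cite{KN}, which has been combined with moving planes for smooth water waves \cite{CEW}. In our setting the inverse functions are only $C^1$, so their equation cannot be linearized. We overcome this by doubling the variables, in the spirit of Ishii and Lions \cite{IL} and Barles \cite{Ba}. The same tool shows that flat level sets are Lipschitz graphs (Lemma \ref{lem:graph}). Results of this type, and the iteration behind them, originate with Caffarelli \cite{Ca}; see \cite{Fe,DFS} for free boundary regularity for fully nonlinear equations. We include a short proof adapted to \eqref{eq:main}.

Theorem \ref{thm:bounded} is proved in section \ref{section:2} and Theorem \ref{thm:exterior} in section \ref{section:3}. Appendix \ref{section:A} contains the doubling argument.

\section{Proof of Theorem \ref{thm:bounded}}\label{section:2}

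Conditions (F1)--(F3) are in force from now on. Let $u$ be a solution as in Theorem \ref{thm:bounded} or Theorem \ref{thm:exterior}, extended by zero to $\RN$. The lemmas and propositions of this section cover both cases. The function $u$ is bounded and uniformly continuous, the set $\{0<u<s\}$ is bounded for small $s$, and
\begin{equation}\label{eq:bc}
|Du(x)|\to c\quad{\rm as}\ u(x)\to0,\ x\in\Omega .
\end{equation}
Replacing $s$ by $\min\{s,\sup u\}$ in $F$, we may assume that (F2) holds with one constant $L$ for all $s,t\ge0$. We shall often use that a continuous function $w\ge0$ on a ball, which is $C^1$ with $|Dw|\le C$ in $\{w>0\}$, is $C$-Lipschitz.

A subsolution satisfies $F\ge0$ in the viscosity sense, and a supersolution satisfies $F\le0$. We recall four standard facts.
\begin{enumerate}
\item[(a)] If $w_1$ is a continuous subsolution and $w_2$ a continuous supersolution in an open set, then $w=w_1-w_2$ satisfies
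\begin{equation}\label{eq:diff}
\cM^+(D^2w)+L|Dw|+L|w|\ge0 .
\end{equation}
The term $L|w|$ can be omitted if $w_1>w_2$ and both take their values in an interval on which $F$ is nonincreasing in $s$. This follows directly from \cite[Theorem 3.2]{CIL}; see also \cite{DS}.
\item[(b)] If $w\ge0$ satisfies $\cM^-(D^2w)-L|Dw|-Lw\le0$ in a domain, then $w\equiv0$ or $w>0$. In the second case, in each ball contained in the domain, $w$ is bounded below by a positive multiple of the distance to the boundary of that ball \cite{BDL,DS}.
\item[(c)] For each $R$ there is an $m>0$ with the following property. If $E\subset B_R$ is open, $|E|\le m$, $w\in C(\overline E)$ satisfies \eqref{eq:diff} in $E$ and $w\le0$ on $\partial E$, then $w\le0$ in $E$ \cite{CCKS,DS}.
\item[(d)] Solutions satisfy interior $C^{1,\alpha}$ estimates which depend only on $N,\lambda,\Lambda$ and on upper bounds for $L$, $|F(0,0,0)|$ and their supremum \cite{CC,Sw}.
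\end{enumerate}

For $\mu\in\R$, set
\[
\Sigma_\mu:=\{x_1>\mu\},\qquad x^\mu:=(2\mu-x_1,x_2,\dots,x_N),\qquad u_\mu(x):=u(x^\mu).
\]
By (F3), $u_\mu$ solves the equation where it is positive. We first deal with the interior of $\Omega$.

\begin{lema}\label{lem:interior}
Suppose that $u\le u_\mu$ in $\Sigma_\mu$ and $u\not\equiv u_\mu$. Then $\partial_1u<0$ on $\Omega\cap\partial\Sigma_\mu$. Moreover, for each compact $E\subset\Omega$ we have $u\le u_\nu$ in $E\cap\Sigma_\nu$ for all $\nu$ close to $\mu$.
\end{lema}

\begin{proof}
Both $u$ and $u_\mu$ are positive in $\Omega\cap\Sigma_\mu$. By (a) and (b), in each component of this set either $u<u_\mu$ or $u\equiv u_\mu$.

Suppose that $u\equiv u_\mu$ in a component $\Omega_1$, and let $S$ be the union of $\overline{\Omega_1}$ and its mirror image. Then $u=u_\mu$ on $S$. We check that every $x\in S\cap\Omega$ is an interior point of $S$. Since $u(x^\mu)=u(x)>0$, we may assume $x\in\overline{\Omega_1}$. If $x\in\Sigma_\mu$, then $x\in\Omega_1$. If $x\in\partial\Sigma_\mu$, take a ball $B\subset\Omega$ centered at $x$. The half ball $B\cap\Sigma_\mu$ meets $\Omega_1$, so it lies in $\Omega_1$, and $B\subset S$. As $\Omega$ is connected, we get $\Omega\subset S$ and therefore $u\equiv u_\mu$, which is excluded.

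Thus $u<u_\mu$ in $\Omega\cap\Sigma_\mu$, and (b) gives $-2\partial_1u=\partial_1(u_\mu-u)>0$ on $\Omega\cap\partial\Sigma_\mu$.

If the last assertion fails, there are $\nu_n\to\mu$ and $y_n\in E\cap\Sigma_{\nu_n}$ with $u(y_n)>u_{\nu_n}(y_n)$ and $y_n\to y\in E$. The strict inequality just proved forces $y\in\partial\Sigma_\mu$. Then the mean value theorem gives $\partial_1u(y)\ge0$, a contradiction.
\end{proof}

The heart of the paper is the following comparison principle near $\partial\Omega$.

\begin{prop}\label{prop:layer}
There exists an $s_1>0$ such that, for every $\mu\in\R$,
\[
u\le u_\mu\quad{\rm in}\ \Sigma_\mu\cap\{u\ge s_1\}\qquad\Longrightarrow\qquad u\le u_\mu\quad{\rm in}\ \Sigma_\mu .
\]
\end{prop}

We postpone its proof and show how it yields the theorem.

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Since $\Omega$ is bounded, the inequality $u\le u_\nu$ in $\Sigma_\nu$ holds for large $\nu$ and fails for very negative $\nu$. Hence
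\[
\mu_*:=\inf\{\mu\ |\ u\le u_\nu\ {\rm in}\ \Sigma_\nu\ \text{for all}\ \nu\ge\mu\}
\]
is finite, and $u\le u_{\mu_*}$ in $\Sigma_{\mu_*}$. Suppose $u\not\equiv u_{\mu_*}$. Lemma \ref{lem:interior} with $E=\{u\ge s_1\}$ and Proposition \ref{prop:layer} show that $u\le u_\nu$ in $\Sigma_\nu$ for all $\nu$ close to $\mu_*$. This contradicts the definition of $\mu_*$. Therefore $u\equiv u_{\mu_*}$.

Place the origin at the center of the smallest closed ball containing $\partial\Omega$. Every hyperplane of symmetry of $u$ contains this point, so $\mu_*=0$. By (F3), the argument applies in every direction. Thus $u$ is radial and nonincreasing in $|x|$, and $\Omega=\{u>0\}$ is a ball. Lemma \ref{lem:interior} with $\mu>0$ gives the strict monotonicity.
\end{proof}

It remains to prove Proposition \ref{prop:layer}. The case $c=0$ is the simpler one.

\begin{proof}[Proof of Proposition \ref{prop:layer} for $c=0$]
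By \eqref{eq:bc}, $u$ is differentiable at each of its zeros, with vanishing gradient. If $F(0,0,0)\ge0$, then (b) applies to $u$ in a ball contained in $\Omega$ and touching $\partial\Omega$, which is incompatible with this. Hence $F(0,0,0)<0$.

We claim that $u$ is a supersolution in all of $\RN$. Otherwise there are a zero of $u$, say the origin, and a matrix $A$ with $F(A,0,0)>0$ such that $u-\frac12Ax\cdot x$ has a strict local minimum at $0$. By (F1), $A$ has an eigenvalue $\alpha>0$; let $e$ be a corresponding unit eigenvector. For small $t>0$, the function
\[
u(x)-\tfrac12Ax\cdot x-te\cdot x
\]
has a nonpositive local minimum at a point $y_t$, and $y_t\to0$ as $t\to0$. Since $F(A,Ay_t+te,u(y_t))>0$ for small $t$, we have $y_t\notin\Omega$. Thus $u(y_t)=0$ and $Ay_t=-te$. The minimum value is then $t^2/(2\alpha)>0$. This contradiction proves the claim.

By the claim and (a), $u-u_\mu$ satisfies \eqref{eq:diff} in $E:=\Sigma_\mu\cap\{u>u_\mu\}$, and it vanishes on $\partial E$. The hypothesis gives $E\subset\{0<u<s_1\}$. The latter set is bounded, and its measure tends to $0$ with $s_1$. For small $s_1$, (c) shows that $E$ is empty.
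\end{proof}

In the rest of this section $c>0$. Replacing $u$ by $u/c$ and $F$ by $c^{-1}F(cX,cp,cs)$, we assume $c=1$. We write $x=(x',x_N)$, and $D'$ is the gradient in the first $N-1$ variables. A constant is called universal if it depends only on $N,\lambda,\Lambda$, and $C$ denotes such constants.

\begin{defi}
Let $0<\omega\le1/2$. A continuous function $w\ge0$ on $B_8$ is an \emph{$\omega$-flat solution} if the following hold.
\begin{enumerate}
\item[(i)] In $\{w>0\}$, $w$ is a $C^1$ viscosity solution of $\widetilde F(D^2w,Dw,w)=0$. Here $\widetilde F$ satisfies (F1), (F2) with $L\le\omega$, and $|\widetilde F(0,0,0)|\le\omega$.
\item[(ii)] $\big||Dw|-1\big|\le\omega$ in $\{w>0\}$, and $|Dw|\to1$ uniformly as $w\to0^+$.
\item[(iii)] $(x_N-\omega)_+\le w\le(x_N+\omega)_+$ in $B_8$.
\end{enumerate}
\end{defi}

Near a point where $w>0$ and $\partial_Nw>0$, the relation $w(\xi,h(\xi,s))=s$ defines a $C^1$ function $h$ of $(\xi,s)\in\R^{N-1}\times\R$. We call it the inverse of $w$. The next proposition compares two inverses at equal heights.

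\begin{prop}\label{prop:two}
There are universal positive constants $\lambda_0\le\Lambda_0$, $\beta_0$ and $C_0$ with the following property. Let $w_1,w_2$ be $\omega$-flat solutions for the same operator, and suppose that
\[
w_1(x)=w_2(y)=\bar s>0,\quad |D'w_1(x)|\le\partial_Nw_1(x),\quad |D'w_2(y)|\le\partial_Nw_2(y).
\]
Let $h_1,h_2$ be their inverses near $x$ and $y$. Let $\Phi$ and $\Psi$ be $C^2$ near $x'-y'$ and $(x',\bar s)$ respectively, evaluate their derivatives at these points, and put
\[
Z(\xi,\zeta,s):=h_1(\xi,s)-h_2(\zeta,s)-\Phi(\xi-\zeta)-\Psi(\xi,s).
\]

\emph{(i)} If $Z$ has a local maximum at $(x',y',\bar s)$ and $|D\Psi|\le\beta_0$, then
\[
\lambda_0\kappa\le\cP(D^2\Psi)+C_0|D\Psi|\left(|D\Psi|\,\|D^2\Phi\|+\|D^2\Psi\|+\omega\right).
\]
Here $\cP:=\mathcal M^+_{\lambda_0,\Lambda_0}$, and $\kappa\ge0$ is the negative part of the least eigenvalue of $D^2\Phi$.

\emph{(ii)} If the restriction of $Z$ to $\{s\ge\bar s\}$ has a local maximum at $(x',y',\bar s)$, then
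\[
-\partial_s\Psi\le|D\Phi|\,|D'\Psi|+3\big||Dw_1(x)|-1\big|+3\big||Dw_2(y)|-1\big| .
\]
\end{prop}

The proof is given in Appendix \ref{section:A}. We use this proposition twice. First we compare a solution with itself, and find that its inverse is single valued.

\begin{lema}\label{lem:graph}
For each $\delta\in(0,1/64]$ there is an $\omega\in(0,\delta/2]$, depending only on $\delta,N,\lambda,\Lambda$, such that every $\omega$-flat solution $w$ has the following properties. For $|\xi|<2$ and $0<s<2$, the equation $w(\xi,h)=s$ has exactly one solution $h=h(\xi,s)$. The function $h$ is $C^1$ with $|D'h|\le\delta$, and
\begin{equation}\label{eq:cone}
|D'w|\le\delta\,\partial_Nw,\quad \partial_Nw\ge\tfrac12\qquad{\rm in}\ \{|x'|<2,\ 0<w<2\}.
\end{equation}
\end{lema}

\begin{proof}
For $2\le r\le3$, let
\[
\Gamma(r):=\left\{(x,y,s)\in\overline{B_7}\times\overline{B_7}\times(0,r]\ \Big|\ |x'|\le r,\ w(x)\le s\le w(y)\right\}.
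\]
Define $\eta_j:=2^{1-j}\omega$, $\delta_0:=\delta/2$, $r_0:=3$ and
\[
\delta_{j+1}:=\delta_j+\eta_j^{1/2},\qquad r_{j+1}:=r_j-\eta_j^{1/4}.
\]
For small $\omega$ we have $\delta_j\le\delta$ and $r_j\ge2$ for all $j$. We prove by induction that
\begin{equation}\label{eq:ind}
x_N-y_N\le\delta_j|x'-y'|+\eta_j\quad{\rm on}\ \Gamma(r_j).
\end{equation}
On $\Gamma(3)$, flatness gives $x_N\le s+\omega$ and $y_N\ge s-\omega$. So \eqref{eq:ind} holds for $j=0$.

Assume \eqref{eq:ind} for some $j$, write $\eta=\eta_j$, and set
\[
\Theta(t):=\delta_jt+\eta-\tfrac12(\eta^{1/2}-t)_+^2\qquad(t\ge0).
\]
Then $\Theta(0)=\eta/2$, $0\le\Theta'\le\delta_{j+1}$, and $\Theta''=-1$ in $(0,\eta^{1/2})$. If \eqref{eq:ind} fails for $j+1$, there is a point $(\hat x,\hat y,\hat s)\in\Gamma(r_{j+1})$ with $\hat x_N-\hat y_N>\Theta(|\hat x'-\hat y'|)$. Put
\[
\Phi:=\Theta(|\cdot|),\qquad \Psi(\xi,s):=(2|z|-z_N)^4,\quad{\rm where}\ z:=(\xi-\hat x',s-\hat s).
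\]
The function $\Psi$ is $C^2$, $\Psi\ge|z|^4$, and
\begin{equation}\label{eq:psi}
|D'\Psi|\le-2\partial_s\Psi,\qquad-\partial_s\Psi\ge4(\hat s-s)^3\qquad{\rm for}\ s<\hat s .
\end{equation}
For $0<s_0<\hat s/2$, let $(x,y,s)$ maximize
\[
x_N-y_N-\Phi(x'-y')-\Psi(x',s)
\]
on the compact set $\Gamma(r_j)\cap\{s\ge s_0\}$. The maximum is positive. Write $t:=|x'-y'|$ and $d:=x_N-y_N$. From \eqref{eq:ind} we obtain
\[
t<\eta^{1/2},\qquad|z|<\eta^{1/4},\qquad\eta/2<d\le2\omega .
\]
In particular $|x'|<r_j$, $s<r_j$ and $x,y\in B_5$. Furthermore $w(x)=s=w(y)$, since otherwise we could raise $x$ or lower $y$.

\step{1}{One has $t\ge\eta/4$.}

Since $\Phi$ is $\delta$-Lipschitz, maximality in $y$ implies
\begin{equation}\label{eq:below}
b\in\overline{B_7},\ w(b)\ge s\quad\Longrightarrow\quad b_N\ge y_N-\delta|b'-y'| .
\end{equation}
Follow an integral curve of the continuous field $Dw/|Dw|$ from $y$ for a length $d$, and let $b$ be its endpoint. Then $|b-y|\le d$ and $w(b)\ge s+(1-\omega)d$. As $w$ is $(1+\omega)$-Lipschitz, every point of $\{w\le s\}$ is at distance at least $(1-2\omega)d$ from $b$.

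By \eqref{eq:below}, the point $(b',y_N-\delta d)$ belongs to $\{w\le s\}$ and lies below $b$. Hence $b_N-y_N\ge(1-2\omega-\delta)d$, and
\[
|b-y-de_N|^2\le2(2\omega+\delta)d^2\le d^2/16 .
\]
Since also $|x-b|\ge(1-2\omega)d$, we get $t=|x-y-de_N|\ge d/2\ge\eta/4$.

\step{2}{Inequality \eqref{eq:ind} holds for $j+1$.}

By Step 1, $\Phi$ is smooth near $x'-y'$. At the maximum point, with $\kappa$ as in Proposition \ref{prop:two},
\[
|D\Phi|\le\delta,\quad\kappa=1,\quad\|D^2\Phi\|\le\eta^{-1},\quad|D\Psi|\le C\eta^{3/4},\quad\|D^2\Psi\|\le C\eta^{1/2}.
\]
By the Lagrange multiplier rule, $Dw(x)$ and $Dw(y)$ are positive multiples of $(-D\Phi-D'\Psi,1)$ and $(-D\Phi,1)$ respectively. So for small $\omega$, Proposition \ref{prop:two} applies with $w_1=w_2=w$.

If $s>s_0$, part (i) gives $\lambda_0\le C\eta^{1/2}\le C\omega^{1/2}$, which is false for small $\omega$. If $s=s_0$, part (ii) and \eqref{eq:psi} give
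\[
2(\hat s/2)^3\le-\tfrac12\partial_s\Psi\le6\sup_{\{w=s_0\}}\big||Dw|-1\big| ,
\]
which is false if $s_0$ was chosen small enough. This completes the induction.

\step{3}{Conclusion.}

Letting $j\to\infty$, we obtain $x_N-y_N\le\delta|x'-y'|$ on $\Gamma(2)$. This gives the uniqueness of $h(\xi,s)$, and its existence follows from flatness. It also shows that, if $|x'|<2$ and $0<w(x)<2$, then $Dw(x)\cdot b\le0$ for every vector $b$ with $b_N<-\delta|b'|$. Together with $|Dw|\ge1-\omega$, this yields \eqref{eq:cone}. The implicit function theorem gives the remaining assertions.
\end{proof}

The second application of Proposition \ref{prop:two} concerns two different solutions.

\begin{lema}\label{lem:compare}
There are universal $\theta\in(0,1/8)$, $\delta\in(0,1/64]$ and $\omega$ as in Lemma \ref{lem:graph} with the following property. Let $h_1,h_2$ be the inverses of two $\omega$-flat solutions for the same operator. Let $E$ be a relatively closed subset of $Q:=\{|\xi|\le1,\ 0<s\le\theta\}$, and let $0<\eps\le\delta$. Assume that $h_1-h_2\le\eps$ in $E$. Assume also that $h_1\le h_2$ on $E\cap\{s=\theta\}$ and on the boundary of $E$ relative to $Q$. Then
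\[
h_1-h_2\le\eps/4\quad{\rm on}\ E\cap\{\xi=0\}.
\]
\end{lema}

\begin{proof}
Fix $A>0$ with $2(N-1)\Lambda_0-2A\lambda_0=-1$, and $\theta>0$ with $\theta+A\theta^2=1/8$. Set
\[
\Phi(\xi):=\frac{\delta}{2\eps}|\xi|^2,\qquad\Psi(\xi,s):=\eps\left(|\xi|^2+\tfrac18-s-As^2\right).
\]
Then $\cP(D^2\Psi)=-\eps$ and $\Psi\ge\eps|\xi|^2$ in $Q$.

Suppose that $h_1-h_2>\eps/4$ at some $(0,\hat s)\in E$. For $0<s_0<\hat s$, let $(\xi,\zeta,s)$ maximize the function $Z$ of Proposition \ref{prop:two} on the compact set given by $(\xi,s)\in E$, $s\ge s_0$ and $|\xi-\zeta|\le1/2$. The maximum is at least $Z(0,0,\hat s)>\eps/8$.

Put $t:=|\xi-\zeta|$. Comparing with the point $(\xi,\xi,s)$ and using $|D'h_2|\le\delta$, we find
\[
0\le h_2(\xi,s)-h_2(\zeta,s)-\Phi(\xi-\zeta)\le\delta t-\frac{\delta t^2}{2\eps}\le\frac{\delta\eps}2<\frac\eps8 .
\]
Hence $t\le2\eps<1/2$ and $(h_1-h_2)(\xi,s)>\Psi(\xi,s)\ge\eps|\xi|^2$. By the hypotheses, $|\xi|<1$, $s<\theta$, and $(\xi,s)$ is an interior point of $E$. At the maximum point we have
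\[
|D\Phi|=|D'h_2|\le\delta,\qquad\|D^2\Phi\|=\delta/\eps,\qquad|D\Psi|+\|D^2\Psi\|\le C\eps .
\]

If $s>s_0$ and $\delta$ is small, Proposition \ref{prop:two} (i) gives
\[
0\le-\eps+C\eps(\delta+\eps+\omega)\le-\eps+3C\delta\eps .
\]
This is false for a small universal $\delta$. If $s=s_0$, part (ii) gives $\eps\le2\delta\eps+o(1)$ as $s_0\to0$, which is false for small $s_0$.
\end{proof}

We now return to $u$. Since $\Omega$ might lie on both sides of its boundary, we have to isolate one side. For $y\in\Omega$ and $r>0$, let $\Omega_{y,r}$ be the component of $\Omega\cap B_{8r}(y)$ which contains $y$, and set
\[
u^{y,r}(x):=r^{-1}\left(u\,\chi_{\Omega_{y,r}}\right)(y+rx),\qquad x\in B_8 .
\]
This function is continuous. Where it is positive, it solves the equation for the operator $F_r(X,p,s):=rF(X/r,p,rs)$.

\begin{lema}\label{lem:flat}
Let $0<\omega\le1/2$. If $r$ is small enough and $0<u(y)\le r^2$, then $u^{y,r}$ is an $\omega$-flat solution in any orthonormal coordinates with $e_N=Du(y)/|Du(y)|$.
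\end{lema}

\begin{proof}
Take $r_n\to0$ and $y_n$ with $0<u(y_n)\le r_n^2$. It suffices to prove the assertion along a subsequence. Put $w_n(x):=u(y_n+r_nx)/r_n$. By \eqref{eq:bc} and the uniform continuity of $u$, $|Dw_n|\to1$ uniformly in $\{w_n>0\}\cap B_R$ for every $R$. Thus only condition (iii) of the definition needs a proof.

Along a subsequence, $w_n$ converges locally uniformly to a $1$-Lipschitz function $w\ge0$ on $\RN$ with $w(0)=0$. By (d) and the stability of viscosity solutions, $w$ is $C^1$ in $\{w>0\}$ and satisfies there
\[
|Dw|=1,\qquad\cM^-(D^2w)\le0 .
\]

Let $w(z)>0$. An integral curve $\gamma$ of $Dw$ starting at $z$ exists for all $t\ge0$, has unit speed, and satisfies $w(\gamma(t))=w(z)+t$. Since $w$ is $1$-Lipschitz, $\gamma(t)=z+te$ for a unit vector $e$. Letting $t\to\infty$ in $w(x)\ge w(z)+t-|x-z-te|$, we obtain
\[
w(x)\ge\ell(x):=w(z)+e\cdot(x-z)\quad{\rm in}\ \RN .
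\]
Equality holds at $z$, so (b) gives $w=\ell$ in $\{\ell>0\}$. Thus every component of $\{w>0\}$ is a half space, in which $w$ is affine with slope one. There are at most two components.

By a partition of unity, choose smooth vector fields $b_n$ on $\{w_n>0\}\cap B_{10}$ with $|b_n|\le1$ and $b_n\cdot Dw_n\ge1-o(1)$. Here and below $o(1)$ is uniform in $x$. Let $\Omega_n$ be the component of $\{w_n>0\}\cap B_8$ containing $0$. As $w_n$ increases along the flow of $b_n$, the time-one map $T_n$ is defined and continuous on $\Omega_n$, and
\[
|T_nx-x|\le1,\qquad w(T_nx)\ge w_n(x)+1-o(1).
\]
The connected set $T_n(\Omega_n)$ therefore lies in a single component $\{\ell>0\}$ of $\{w>0\}$. We may assume that this component does not depend on $n$. It follows that
\[
\ell(x)\ge\ell(T_nx)-1\ge w_n(x)-o(1)\quad{\rm for}\ x\in\Omega_n .
\]
In particular $0\le\ell(0)\le w(0)=0$, so that $\ell(x)=e\cdot x$.

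On the other hand, $w_n\ge\ell-\sigma_n$ in $B_8$ for some positive $\sigma_n\to0$. The convex set $B_8\cap\{\ell>\sigma_n\}$ lies in $\{w_n>0\}$ and contains the point $T_n0\in\Omega_n$. So it is contained in $\Omega_n$. Altogether,
\[
(e\cdot x-o(1))_+\le u^{y_n,r_n}=w_n\chi_{\Omega_n}\le(e\cdot x+o(1))_+\quad{\rm in}\ B_8 .
\]
Now \eqref{eq:cone}, applied at the origin with $e_N=e$ and $\delta$ arbitrarily small, shows that $Du(y_n)\to e$. Hence we can replace $e$ by $Du(y_n)/|Du(y_n)|$ in the last display.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:layer} for $c=1$]
Let $\theta,\delta,\omega$ be as in Lemma \ref{lem:compare}. Take $r\le\min\{\theta,\delta/2\}$ so small that Lemma \ref{lem:flat} holds with $\omega/2$, and set $s_1:=r^2$. One more smallness condition on $r$, independent of $\mu$, appears in Step 1.

Write $v:=u_\mu$ and $\Sigma:=\Sigma_\mu$. Assume that $u\le v$ in $\Sigma\cap\{u\ge s_1\}$, and suppose for a contradiction that
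\[
M:=\sup_\Sigma(u-v)>0 .
\]
The supremum is attained at a point $\bar y\in\Sigma$, and $M\le u(\bar y)<r^2$.

\step{1}{There is a point $y\in\Sigma$ such that
\[
0<v(y)<u(y)<r^2,\qquad u(y)-v(y)>\frac34M,\qquad\left|\frac{Du(y)}{|Du(y)|}-\frac{Dv(y)}{|Dv(y)|}\right|\le\frac\omega{16}.
\]}

Let $e:=Du(\bar y)/|Du(\bar y)|$. For small $t>0$,
\[
v(\bar y+te)-v(\bar y)\ge u(\bar y+te)-u(\bar y)=t|Du(\bar y)|+o(t).
\]
So $v(\bar y+te)>0$, and the mean value theorem provides $t_n\to0^+$ with
\[
\liminf_{n\to\infty}Dv(\bar y+t_ne)\cdot e\ge|Du(\bar y)| .
\]
By \eqref{eq:bc}, $|Du(\bar y)|$ and $|Dv(\bar y+t_ne)|$ are as close to $1$ as we wish, provided $r$ is small and $n$ is large. The direction of $Dv(\bar y+t_ne)$ is then within $\omega/32$ of $e$. We take $y:=\bar y+t_ne$ with $n$ large.

\medskip

Choose coordinates with $e_N=Du(y)/|Du(y)|$, and put $w_1:=v^{y,r}$ and $w_2:=u^{y,r}$. Lemma \ref{lem:flat} holds for the mirror image $v$ with the same $r$. By Step 1, both $w_1$ and $w_2$ are $\omega$-flat solutions for $F_r$ in these coordinates. Let $h_1,h_2$ be their inverses, and define
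\[
\pi(\xi,s):=y+r\,(\xi,h_1(\xi,s)),\qquad E:=\{(\xi,s)\in Q\ |\ \pi(\xi,s)\in\overline\Sigma\},\qquad\eps:=\frac{2M}r .
\]

\step{2}{The hypotheses of Lemma \ref{lem:compare} are satisfied.}

The set $E$ is relatively closed, and $\eps\le2r\le\delta$. Let $(\xi,s)\in E$ be a point where $h_1>h_2$. By \eqref{eq:cone}, $w_2(\xi,h_1)\ge s+\frac12(h_1-h_2)$. Since $v(\pi)=rs$ and $u(\pi)\ge rw_2(\xi,h_1)$, we obtain
\[
u(\pi)-v(\pi)\ge\frac r2(h_1-h_2)>0 .
\]
This has three consequences. First, $h_1-h_2\le\eps$ by the definition of $M$. Second, $\pi\notin\partial\Sigma$ because $u=v$ there, so $(\xi,s)$ is not on the relative boundary of $E$. Third, $rs=v(\pi)<u(\pi)<s_1\le r\theta$, so $s\ne\theta$. This proves Step 2.

\step{3}{Conclusion.}

Let $s:=v(y)/r\in(0,\theta)$. Then $h_1(0,s)=0$ and $(0,s)\in E$. Lemma \ref{lem:compare} gives $h_2(0,s)\ge-\eps/4$. Moreover $h_2(0,s)<0$, because $w_2(0)>s$. Since $w_2$ is $(1+\omega)$-Lipschitz,
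\[
u(y)-v(y)=r\,(w_2(0)-s)\le r(1+\omega)\frac\eps4\le\frac34M .
\]
This contradicts Step 1, and Proposition \ref{prop:layer} is proved.
\end{proof}

\section{Exterior domains}\label{section:3}

We now prove Theorem \ref{thm:exterior}. Lemma \ref{lem:interior} and Proposition \ref{prop:layer} are already available, so only a neighborhood of infinity needs attention.

\begin{proof}[Proof of Theorem \ref{thm:exterior}]
Place the origin at the center of the smallest closed ball containing $\partial\Omega$. With $a$ as in (F4), choose $R$ such that $u>a$ outside $B_R$. We may assume $s_1\le a$ in Proposition \ref{prop:layer}. Set
\[
U_\mu:=\{x\in\Sigma_\mu\ |\ u(x)>u_\mu(x)\}.
\]

\step{1}{There is no component of $U_\mu$ on which $u_\mu>a$.}

On such a component, $w:=u-u_\mu$ satisfies $\cM^+(D^2w)+L|Dw|\ge0$, by (a) and (F4). It vanishes on the boundary and tends to zero at infinity. Hence it has a positive interior maximum. Applying (b) to $\max w-w$, we see that $w$ is a positive constant. This contradicts its boundary values.

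\step{2}{The number $\mu_*:=\sup\{\mu\ |\ U_\nu=\emptyset\ \text{for all}\ \nu\le\mu\}$ is finite, and $u\equiv u_{\mu_*}$.}

If $\mu<-R$, then $u_\mu>a$ in $\Sigma_\mu$, and $U_\mu=\emptyset$ by Step 1. If $z\notin\Omega$ and $\mu$ is large, then $z^\mu\in U_\mu$. So $\mu_*$ is finite, and $u\le u_{\mu_*}$ in $\Sigma_{\mu_*}$.

Suppose $u\not\equiv u_{\mu_*}$, and put
\[
R':=R+2|\mu_*|+2,\qquad E:=\overline{B_{R'}}\cap\{u\ge s_1\}.
\]
By Lemma \ref{lem:interior}, $U_\nu\cap E=\emptyset$ for all $\nu$ close to $\mu_*$. Since $\partial B_{R'}\subset E$, each component of $U_\nu$ lies either inside or outside $B_{R'}$. Outside $B_{R'}$ we have $u_\nu>a$, so Step 1 rules out the second possibility. Thus $U_\nu\subset\{u<s_1\}$, and Proposition \ref{prop:layer} gives $U_\nu=\emptyset$. This contradicts the definition of $\mu_*$.

\step{3}{Conclusion.}

As in the proof of Theorem \ref{thm:bounded}, $\mu_*=0$ in every direction, so $u$ is radial. The inequalities $u\le u_\nu$ in $\Sigma_\nu$ for $\nu\le0$ show that $u$ is nondecreasing in $|x|$. Hence $\{u=0\}$ is a closed ball or a point. Lemma \ref{lem:interior} with $\mu<0$ gives the strict monotonicity in $\Omega$.
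\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:two}}\label{section:A}

\begin{proof}[Proof of Proposition \ref{prop:two}]
We first derive the equation for an inverse function. For $q=(q',q_N)$ with $q_N>0$, let $p(q):=(-q',1)/q_N$, and let $J(q)$ be the matrix with rows $e_1,\dots,e_{N-1},p(q)$. If $h$ is the inverse of $w$, then $h(x',w(x))=x_N$. Differentiating this identity gives
\begin{equation}\label{eq:hod}
Dw=p(Dh),\qquad\partial_sh=\frac{\sqrt{1+|D'h|^2}}{|Dw|},
\end{equation}
and, for $C^2$ functions, $D^2w=-(\partial_sh)^{-1}J^TD^2h\,J$ with $J=J(Dh)$. Accordingly we set
\[
G(X,q,s):=-\widetilde F\left(-q_N^{-1}J(q)^TXJ(q),\,p(q),\,s\right).
\]
Suppose that a $C^2$ function $\phi$ touches $h_i$ from above. Then $D\phi=Dh_i$ at the contact point, so $\phi$ can be inverted in $s$, and its inverse touches $w_i$ from below. The same holds with above and below exchanged. Therefore $h_1$ and $h_2$ are viscosity solutions of $G(D^2h,Dh,s)=0$.

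By \eqref{eq:hod}, near the points under consideration $Dh_1$ and $Dh_2$ lie in $\{|q'|\le2,\ 1/2\le q_N\le3\}$, and the heights lie in $(0,9)$. For arguments in these sets, $G$ satisfies (F1) with universal constants $\lambda_0,\Lambda_0$, and
\begin{equation}\label{eq:G}
\begin{aligned}
|G(0,q,s)|&\le C\omega,\\
|G(X,q,s)-G(X,\tilde q,t)|&\le C(\|X\|+\omega)|q-\tilde q|+\omega|s-t| .
\end{aligned}
\end{equation}

We begin with (ii). At the maximum point,
\[
D'h_1=D\Phi+D'\Psi,\qquad D'h_2=D\Phi,\qquad-\partial_s\Psi\le\partial_sh_2-\partial_sh_1 .
\]
By \eqref{eq:hod}, $\partial_sh_i$ differs from $\sqrt{1+|D'h_i|^2}$ by at most $3\big||Dw_i|-1\big|$. By convexity,
\[
\sqrt{1+|D\Phi+D'\Psi|^2}\ge\sqrt{1+|D\Phi|^2}-|D\Phi|\,|D'\Psi| .
\]
These inequalities give (ii).

Next we prove (i). Add $|\xi-\zeta-(x'-y')|^4$ to $\Phi(\xi-\zeta)$ and $|(\xi,s)-(x',\bar s)|^4$ to $\Psi$. This makes the maximum strict and does not change the assertion. Then, for large $j$, the function
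\[
h_1(\xi,s)-\Psi(\xi,s)-h_2(\zeta,t)-\Phi(\xi-\zeta)-j(s-t)^2
\]
has a local maximum at a point $(\xi,s,\zeta,t)$ which tends to $(x',\bar s,y',\bar s)$ as $j\to\infty$. Until we pass to the limit, the derivatives of $\Phi$ and $\Psi$ are evaluated at this point.

The theorem on sums \cite[Theorem 3.2]{CIL}, with parameter $1/j$, provides symmetric matrices $X,Y$ such that, with $q:=Dh_2(\zeta,t)$,
\begin{equation}\label{eq:visc}
G(X+D^2\Psi,q+D\Psi,s)\ge0\ge G(Y,q,t),
\end{equation}
and such that, with $H:=D^2\Phi+\frac2j(D^2\Phi)^2$,
\begin{equation}\label{eq:matrix}
Xz\cdot z-Yb\cdot b\le H(z'-b')\cdot(z'-b')\quad\text{whenever}\ z_N=b_N .
\end{equation}
Taking $z=b$ shows that $X\le Y$. Put $P:=\|Y-X\|$. Taking $z=-b=(e',0)$, where $e'$ is a unit eigenvector for the least eigenvalue of $D^2\Phi$, we find
\begin{equation}\label{eq:P}
P\ge4\kappa-o(1)\quad{\rm as}\ j\to\infty .
\end{equation}

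We now estimate $X$ in terms of $P$. Let $b$ and $e$ be unit vectors with $e\perp e_N$. Inserting $z=b+\tau e$ in \eqref{eq:matrix}, we get
\[
2\tau\,Xe\cdot b\le P+\tau^2(\|H\|+\|X\|)\quad\text{for all}\ \tau\in\R .
\]
Hence $|Xe|^2\le P(\|H\|+\|X\|)$. So the matrix $X':=X-X_{NN}\,e_N\otimes e_N$ satisfies
\[
\|X'\|\le C\sqrt{P(\|H\|+\|X\|)} .
\]
The remaining entry is controlled by the equation. Indeed, $G(X,q,t)\le G(Y,q,t)\le0$ bounds $X_{NN}$ from above, and the first inequality in \eqref{eq:visc} bounds it from below. By ellipticity and \eqref{eq:G}, these bounds read
\[
|X_{NN}|\le C\left(\|X'\|+\|D^2\Psi\|+\omega\right).
\]
By Young's inequality, we arrive at
\begin{equation}\label{eq:X}
\|X\|\le C\left(\sqrt{P\|H\|}+P+\|D^2\Psi\|+\omega\right).
\end{equation}

Finally, we subtract the two inequalities in \eqref{eq:visc} and use \eqref{eq:G}:
\[
\begin{aligned}
0&\le\cP(D^2\Psi)+\big[G(X,q+D\Psi,s)-G(X,q,t)\big]+\big[G(X,q,t)-G(Y,q,t)\big]\\
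&\le\cP(D^2\Psi)+C|D\Psi|(\|X\|+\omega)+\omega|s-t|-\lambda_0P .
\end{aligned}
\]
We insert \eqref{eq:X} and note that $|D\Psi|\le2\beta_0$ for large $j$. If $\beta_0$ is a small universal constant, Young's inequality yields
\[
\frac{\lambda_0}2P\le\cP(D^2\Psi)+C_0|D\Psi|\left(|D\Psi|\,\|H\|+\|D^2\Psi\|+\omega\right)+\omega|s-t| .
\]
Letting $j\to\infty$ and using \eqref{eq:P}, we obtain (i).
\end{proof}

\end{document}
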